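\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Space curves of maximal rank and of maximal genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Put $\gamma(d,s)=d(s-1)+1-\binom{s+2}{3}$. We show that for every degree $d$ and
every genus $0\le g\le \max_s\gamma(d,s)$ there is a smooth connected curve
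$C\subset\PP^3$ of maximal rank with $H^1(\cN_C(-1))=0$. For larger $g$ no smooth
connected curve satisfies this vanishing. As a consequence, in the whole Range~A of
Halphen's problem, the maximal genus of a smooth connected curve of degree $d$ on
no surface of degree less than $s$ is $\gamma(d,s)$, and every smaller genus
occurs. This proves conjectures of Hartshorne and Hirschowitz and of Ballico and
Ellia. We also determine all Betti tables of smooth connected space curves with a
linear resolution. The proof uses a reduction that involves only integers. It
rests on the fact that the plane sections of a curve control the unbalanced linear
systems through its quadric sections.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{MN}, Migliore and Nagel investigated tetrahedral curves, whose ideals are
intersections of powers of the ideals of the six coordinate lines in $\PP^3$. They
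found that the minimal ones have a linear resolution. If such a curve has degree
$d$ and generators of degree $s$, its arithmetic genus is
\begin{equation}\label{gamma}
\gamma(d,s):=d(s-1)+1-\binom{s+2}{3}=(s-1)\Bigl(d-\frac{s^2+4s+6}{6}\Bigr).
\end{equation}
Several families of these curves lie on \emph{nice} components of the Hilbert
scheme, meaning generically smooth components of dimension $4d$. Migliore and
Nagel asked how many pairs $(d,g)$ are missed by such minimal curves
\cite[Question 7.4(4)]{MN}.

This paper treats the corresponding question for smooth curves, where the number
$\gamma(d,s)$ has a long history. Halphen \cite{Hal} asked for the maximal genus
$G(d,s)$ of a smooth connected space curve of degree $d$ that lies on no surface
of degree less than $s$. In the so-called Range~A,
\[
\frac{s^2+4s+6}{6}\le d<\frac{s^2+4s+6}{3},
\]
Hartshorne \cite{H} observed that $G(d,s)\le\gamma(d,s)$, and equality was
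conjectured in \cite[p.~364]{HH2}. Fl{\o}ystad \cite{F} and Ballico, Bolondi,
Ellia and Mir\'o-Roig \cite{BBEM} proved equality for $d\ge (s^2+4s+6)/4$. Ballico
and Ellia \cite{BE2} treated the remaining degrees for $s\ge 13.8\cdot 10^5$, and
in that case they realized all smaller genera as well. They conjectured that every
genus between $0$ and $\gamma(d,s)$ occurs throughout Range~A. In the upper half
of the range this was known only for small $\gamma(d,s)-g$, apart from the genera
covered by \cite[Corollary~1]{BE2} and by the results on maximal rank recalled
next.

Both conjectures are special cases of a more basic problem: for which $(d,g)$ is
there a smooth curve whose Hilbert function is the one predicted by Riemann-Roch?
The maximal rank theorems of Hirschowitz \cite{Hi}, Ballico and Ellia \cite{BE1}
and Larson \cite{L1} provide such curves in the Brill-Noether range
$g\le\frac43(d-3)$. Ballico, Ellia and Fontanari \cite{BEF} obtained curves of
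maximal rank for $g\le Kd^{3/2}$, where $K$ is a small constant. The natural limit
of the problem is
\[
\gamma(d):=\max_{s\ge1}\gamma(d,s)\ \sim\ \tfrac{2\sqrt2}{3}\,d^{3/2},
\]
because $g>\gamma(d)$ means that $\chi(\cI_C(t))$ is positive for every $t\ge0$.

Our main result (Theorem \ref{main}) solves the problem up to this limit, with no
exceptions. \emph{For all $d\ge 1$ and $0\le g\le\gamma(d)$ there is a smooth
connected curve $C\subset\PP^3$ of degree $d$ and genus $g$ that has maximal rank,
has the predicted Hilbert function, and satisfies $H^1(\cN_C(-1))=0$.} In
particular, $C$ lies on a nice component. Either of the last two properties forces
$g\le\gamma(d)$.

There are two applications. Corollary \ref{rangeA} proves both conjectures on
Range~A. Corollary \ref{linear} lists all Betti tables of smooth connected curves
with a linear resolution, and shows that each occurs on a nice component. For
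$d\le\binom s2$ the curves can be taken minimal in their even liaison classes, as
in \cite{MN}.

The general strategy is the Horace method of Hirschowitz \cite{Hi}: one adjoins to
a smaller curve a curve on a plane or on a quadric, and then smooths the union.
Planes work for $d$ larger than about $s^2/4$, the range reached in \cite{F,BBEM}.
For smaller $d$ one uses quadrics. The quadric section is usually controlled by the
condition $H^1(\cN_C(-2))=0$, which is hard to carry through an induction. The key
point here (Proposition \ref{quadric}) is that the weaker condition
$H^1(\cN_C(-1))=0$ already controls the quadric section in every bidegree $(p,q)$
with $p\ne q$. This weaker condition survives when one adjoins a curve of type
$(2,b)$ through as many as $2b$ points (Proposition \ref{glue}). That leaves enough
freedom to reduce every case to a nonspecial curve (Proposition \ref{numerical}),
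without using embedded points.

\section{Background}

We work over an algebraically closed field $k$ of characteristic zero, and $R$ is
the coordinate ring of $\PP^3$. A curve $C\subset\PP^3$ has \emph{maximal rank} if
for each $t$ one of $H^0(\cI_C(t))$ and $H^1(\cI_C(t))$ vanishes. We write $\cN_C$
for its normal sheaf and $s(C)$ for the least degree of a surface containing it.
For $t\ge 0$ we have $H^2(\cI_C(t))=H^1(\cO_C(t))$ and $H^3(\cI_C(t))=0$. If $C$
has degree $d$ and arithmetic genus $g$, the Euler characteristic of $\cI_C(t)$ is
\[
\chi(t)=\chi_{d,g}(t):=\binom{t+3}{3}-(dt+1-g).
\]
Note that
\begin{equation}\label{chi}
\chi(s-1)=g-\gamma(d,s)\quad\text{and}\quad
\chi(s)-\chi(s-1)=\binom{s+2}{2}-d.
\end{equation}

\begin{definition}
A triple of integers $(s,d,g)$ is \emph{admissible} if $s,d\ge1$, $g\ge0$ and
$\chi_{d,g}(s-1)\le0\le\chi_{d,g}(s)$. A curve $C\subset\PP^3$ is \emph{$s$-good}
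if it is smooth and connected and
\begin{equation}\label{good}
H^0(\cI_C(s-1))=H^1(\cI_C(s))=H^2(\cI_C(s-1))=H^1(\cN_C(-1))=0.
\end{equation}
A triple $(s,d,g)$ is \emph{realized} if there is an $s$-good curve of degree $d$
and genus~$g$.
\end{definition}

The ideal sheaf of an $s$-good curve is $(s+1)$-regular. So the curve has maximal
rank, and $h^0(\cI_C(t))$ equals $0$ for $t<s$ and $\chi(t)$ for $t\ge s$. The
conditions \eqref{good} are open in flat families of local complete intersection
curves.

A finite set $A$ on an irreducible projective surface has \emph{maximal rank for}
a line bundle $\cL$ if $H^0(\cL)\to H^0(\cL|_A)$ is injective or surjective. This
is an open condition, and it is preserved by adding a general point. If
$H^1(\cL)=0$, it gives $H^0(\cI_A\otimes\cL)=0$ when $|A|\ge h^0(\cL)$, and
$H^1(\cI_A\otimes\cL)=0$ when $|A|\le h^0(\cL)$. Ideal sheaves of finite sets are
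always taken on the surface.

The next lemma is well known; see \cite{HH1} and \cite{P}.

\begin{lemma}\label{deform}
Let $X\subset\PP^3$ be a connected curve of degree $d$ with at most nodes as
singularities, and assume $H^1(\cN_X(-1))=0$. Let $U$ be a neighborhood of $X$ in
the Hilbert scheme.
\begin{itemize}
\item[(i)] The Hilbert scheme is smooth of dimension $4d$ at $X$, and $U$ contains
smooth connected curves.
\item[(ii)] If $X$ is smooth and transversal to a plane $H$, then a general set of
$d$ points of $H$ equals $C\cap H$ for some smooth connected curve $C\in U$.
\item[(iii)] For such a curve $C$ and $t\ge0$, we have $H^0(\cI_C(t))=0$ if
$\binom{t+2}{2}\le d$, and $H^2(\cI_C(t-1))=0$ if $\binom{t+2}{2}\ge d$.
\end{itemize}
\end{lemma}

\begin{proof}
The sheaf $\cN_X$ is $0$-regular, so it is globally generated and $H^1(\cN_X)=0$.
Hence the Hilbert scheme is smooth of dimension $\chi(\cN_X)=4d$ at $X$. A general
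section of $\cN_X$ has non-zero image in $T^1_X$ at every node. A one-parameter
deformation in this direction therefore smooths $X$. This gives (i).

The differential of $C\mapsto C\cap H$ at $X$ is
$H^0(\cN_X)\to H^0(\cN_X|_{X\cap H})$, which is surjective. So this map is smooth
near $X$, and (ii) follows.

For (iii), use $0\to\cI_C(n-1)\to\cI_C(n)\to\cI_{C\cap H}(n)\to0$. In the first
case the last sheaf has $H^0=0$ for all $n\le t$. In the second case it has
$H^1=0$ for all $n\ge t$, and we conclude by Serre vanishing.
\end{proof}

Our induction starts from the maximal rank theorem for nonspecial curves. Recall
that for $d\ge g+3$ the smooth connected curves of degree $d$ and genus $g$ with
$H^1(\cO_C(1))=0$ form an irreducible open subset of the Hilbert scheme.

\begin{theorem}[\cite{BE1}; see \cite{Hi} for $g=0$]\label{BE}
For $g\ge0$ and $d\ge g+3$, the general member of this family has maximal rank.
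\end{theorem}

\section{Quadric Sections}

Let $Q\subset\PP^3$ be a smooth quadric, $H$ a plane, and $v$ a point outside
$Q\cup H$. Projection from $v$ is a double cover $\pi:Q\to H$ with
$\pi^*\cO_H(1)=\cO_Q(1,1)$. Let $\iota$ be its involution. We first study the
intersection of $Q$ with general lines through $v$.

\begin{lemma}\label{fibres}
Let $p,q\ge0$ with $p\ne q$. If $A\subset H$ is a general set of $r$ points, then
$\pi^{-1}(A)$ has maximal rank for $\cO_Q(p,q)$.
\end{lemma}

\begin{proof}
We use induction on $\min\{p,q\}$ and, for fixed $(p,q)$, on $r$. The case $r=0$
is trivial. Assume the statement for $r$, let $A$ be a general set of $r$ points,
and put
\[
W=H^0(\cI_{\pi^{-1}(A)}(p,q)),\qquad w=\dim W.
\]
If $w\le1$, then no non-zero element of $W$ vanishes on a further general fibre,
and we are done. So let $w\ge2$. Then $w=(p+1)(q+1)-2r$, and we must show that a
general fibre of $\pi$ imposes two conditions on $W$.

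Suppose that it does not. Then the quotient of any two non-zero elements of $W$ is
invariant under $\iota$, so it is a rational function on $H$. Hence
\[
W=f\cdot\pi^*V,
\]
where $V\subset H^0(\cO_H(t))$ is a $w$-dimensional space of forms without a
common factor, $t\ge1$, and $f$ is a non-zero rational section of
$\cO_Q(p-t,q-t)$. Since $\pi^*V$ has only finitely many base points, $f$ is
regular. In particular $t\le\min\{p,q\}$.

Let $A_1$ be the set of points of $A$ on whose entire fibre $f$ vanishes, and let
$A_2=A\setminus A_1$. All forms in $V$ vanish on $A_2$. There are only finitely
many possibilities for $t$ and for the partition of $A$. Since $A$ is general, we
may therefore assume that $A_2$ has maximal rank for $\cO_H(t)$ and, by the outer
induction, that $\pi^{-1}(A_1)$ has maximal rank for $\cO_Q(p-t,q-t)$. Thus
\[
2|A_1|\le(p-t+1)(q-t+1)-1,\qquad |A_2|\le\binom{t+2}{2}-w.
\]
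Substituting into $w=(p+1)(q+1)-2|A_1|-2|A_2|$ we get
\[
w\ge t(p+q+2-t)+1-(t+1)(t+2)+2w,
\]
that is, $w\le 1+t(2t+1-p-q)$. But $p\ne q$ gives $p+q\ge2t+1$. So $w\le1$, a
contradiction.
\end{proof}

We transfer this to curves by the familiar degeneration of a curve to the cone
over a plane section.

\begin{proposition}\label{quadric}
Let $X\subset\PP^3$ be a smooth connected curve of degree $d$ with
$H^1(\cN_X(-1))=0$. Let $0\le\eps\le2d$, and let $B$ be a finite set of pairs
$(p,q)$ with $p,q\ge0$ and $p\ne q$. Then every neighborhood of $X$ in the Hilbert
scheme contains a smooth connected curve $C$ with the following property. There
are a smooth quadric $S$ transversal to $C$ and a partition
\[
C\cap S=\Gamma\sqcup Z,\qquad|\Gamma|=\eps,
\]
such that $\Gamma$ and $Z$ have maximal rank for $\cO_S(p,q)$ for all
$(p,q)\in B$.
\end{proposition}

\begin{proof}
Choose $H$ transversal to $X$, and $Q$ and $v$ as above. Take general points
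$P_1,\dots,P_d\in Q$ and form the list
\[
P_1,\ \iota(P_1),\ P_2,\ \iota(P_2),\ \dots,\ P_d,\ \iota(P_d).
\]
Let $\Gamma_0$ consist of the first $\eps$ entries and $Z_0$ of the others. Each
of these sets is a union of general fibres of $\pi$ and at most one further
general point. By Lemma \ref{fibres}, both have maximal rank for all
$(p,q)\in B$. By Lemma \ref{deform}(ii), the given neighborhood contains a smooth
connected curve $C$ with $C\cap H=\{\pi(P_1),\dots,\pi(P_d)\}$.

Choose coordinates with $H=\{x_3=0\}$ and $v=(0:0:0:1)$. Since $v\notin Q$, the
formula
\[
\lambda_\tau(x_0:x_1:x_2:x_3)=(x_0:x_1:x_2:\tau x_3)
\]
defines a morphism $\lambda:Q\times\mathbb A^1\to\PP^3$, and $\lambda_0=\pi$. The
scheme $Y=\lambda^{-1}(C)$ is proper over $\mathbb A^1$ and is locally defined by
two equations. Its fibre over $0$ is the reduced set $\Gamma_0\sqcup Z_0$. By the
Jacobian criterion, $Y$ is finite and \'etale over a neighborhood of $0$. After an
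\'etale base change it is a disjoint union of $2d$ sections, so the partition
extends to the nearby fibres. Maximal rank is an open condition. Hence, for some
$\tau\ne0$, the fibre $Y_\tau\subset Q$ is reduced and has a partition with the
required properties.

Finally, $\lambda_\tau$ is the restriction of an automorphism of $\PP^3$. It maps
$Q$ to a smooth quadric $S$, and $Y_\tau$ to $C\cap S$.
\end{proof}

\begin{remark}
The hypothesis $p\ne q$ is needed. An elliptic quartic satisfies
$H^1(\cN_C(-1))=0$, but its quadric sections impose only seven conditions on
$\cO(2,2)$. Lemma \ref{fibres} can be read as an interpolation statement for the
Schwarzenberger bundles $\pi_*\cO_Q(p,q)$ of \cite{Sch}.
\end{remark}

\section{Adjoining a Curve on a Plane or on a Quadric}

The normal bundle computation in the next proof is of a standard kind; compare
\cite{HH1} and \cite{L2}.

\begin{proposition}\label{glue}
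Let $C\subset\PP^3$ be a smooth connected curve with $H^1(\cN_C(-1))=0$. Let $S$
be a smooth surface of degree $e\le2$ transversal to $C$, and write
$C\cap S=\Gamma\sqcup Z$ with $\Gamma\ne\emptyset$. Assume one of the following:
\begin{itemize}
\item[(P)] $e=1$, $\cL=\cO_S(\delta)$ with $\delta\ge1$, and
$H^1(\cI_\Gamma(\delta-1))=H^0(\cI_\Gamma(\delta-3))=0$;
\item[(Q)] $e=2$, $\cL=\cO_S(2,b)$ with $b\ge1$, and $H^1(\cI_\Gamma(1,b-1))=0$.
\end{itemize}
Then there is a smooth connected curve $D\in|\cL|$ with $C\cap D=\Gamma$. The
union $X=C\cup D$ is a connected nodal curve with $H^1(\cN_X(-1))=0$, and there
are exact sequences
\begin{equation}\label{residual}
0\to\cI_C(t-e)\to\cI_X(t)\to\cI_Z\otimes\cL^{-1}(t)\to0.
\end{equation}
\end{proposition}

\begin{proof}
In both cases $H^1(\cI_\Gamma\otimes\cL(-1))=0$ and $H^2(\cL(-2))=0$. So
$\cI_\Gamma\otimes\cL$ is $0$-regular, hence globally generated. The zero locus
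$D$ of a general section is therefore smooth at $\Gamma$ and misses $Z$. It is
smooth elsewhere by Bertini's theorem, and it is connected since $\cL$ is ample.

At a point of $\Gamma$ there are regular parameters $x,y,u$ with
\[
\cI_S=(u),\qquad\cI_C=(x,y),\qquad\cI_D=(y,u),\qquad\cI_X=(y,xu).
\]
Thus $X$ is nodal, $X\cap S=D\sqcup Z$ as a scheme, and $\cI_X:\cI_S=\cI_C$. This
gives \eqref{residual}.

\medskip\noindent\textbf{Claim:} \emph{$\cN_X$ has a filtration with quotients
$\cO_D(e)(\Gamma)$, $\cN_C$ and $\cL|_D(-\Gamma)$.}
\medskip

Away from $\Gamma$, a local section $\varphi$ of $\cN_X$ gives sections of $\cN_D$
and of $\cN_C$. Let $\alpha(\varphi)$ be the image of the first under
$\cN_D\to\cN_S|_D=\cO_D(e)$, and let $\beta(\varphi)$ be the second. At a node,
$\varphi$ is given by an arbitrary pair of elements $\varphi(y),\varphi(xu)$ of
$\cO_X$. In these terms
\[
\alpha(\varphi):\ u\mapsto\frac{\varphi(xu)|_D}{x},\qquad\qquad
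\beta(\varphi):\ y\mapsto\varphi(y)|_C,\quad x\mapsto\frac{\varphi(xu)|_C}{u}.
\]
So $\alpha$ maps $\cN_X$ onto $\cO_D(e)(\Gamma)$. Its kernel $\cN'$ is defined at
a node by $\varphi(xu)\in u\cO_X$, and hence $\beta$ maps $\cN'$ onto $\cN_C$. The
kernel of $\beta|_{\cN'}$ equals $\cN_{D/S}$ away from $\Gamma$. At a node it is
defined by $\varphi(xu)=0$ and $\varphi(y)\in x\cO_X$. So it is
$\cN_{D/S}(-\Gamma)=\cL|_D(-\Gamma)$, and the claim follows.

It remains to see that each quotient has $H^1=0$ after a twist by $-1$. For
$\cN_C$ this is our assumption. For $\cL|_D(-\Gamma)$ it follows from
\[
0\to\cO_S(-1)\to\cI_\Gamma\otimes\cL(-1)\to\cL(-1)|_D(-\Gamma)\to0,
\]
because $H^2(\cO_S(-1))=0$. Now consider $\cO_D(e-1)(\Gamma)$. In case (P), its
$H^1$ is dual to $H^0(\omega_D(-\Gamma))=H^0(\cI_\Gamma(\delta-3))=0$. In case
(Q), the sequence
\[
0\to\cO_S(-1,1-b)\to\cO_S(1,1)\to\cO_D(1)\to0
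\]
shows that $H^1(\cO_D(1))=0$, so $H^1(\cO_D(1)(\Gamma))=0$ as well.
\end{proof}

As a first use we settle the initial cases of the induction. The vanishing for the
normal bundle in these cases is known (see \cite{L2}), but the proof is short.

\begin{corollary}\label{base}
An admissible triple $(s,d,g)$ with $s=1$ or $g\le d-3$ is realized.
\end{corollary}

\begin{proof}
If $s=1$, then $g=0$ and $d\le3$. A line, a conic and a twisted cubic are
$1$-good, since $\cN_C(-1)$ is a quotient of $\cO_C^4$.

Now let $s\ge2$ and $g\le d-3$. By Theorem \ref{BE} and admissibility, a general
nonspecial curve satisfies the first three conditions in \eqref{good}. The family
is irreducible, so it suffices to find one nonspecial curve of degree $d$ and
genus $g$ with $H^1(\cN_C(-1))=0$.

Suppose that $C$ is any smooth connected nonspecial curve with this vanishing. By
Lemma \ref{deform}(ii) we may assume that it has a general plane section. We can
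then apply case (P) of Proposition \ref{glue} with $(\delta,|\Gamma|)$ equal to
$(1,1)$, $(2,2)$ or $(2,3)$, as long as $|\Gamma|\le\deg C$. Here $D$ is rational
and $\deg\cO_D(1)(-\Gamma)\ge-1$, so $H^1(\cO_X(1))=0$. By Lemma \ref{deform}(i),
$X$ deforms to a smooth nonspecial curve with the same vanishing. The three
operations add $(1,0)$, $(2,1)$ and $(2,2)$ to the pair (degree, genus). The
second takes a conic to $(4,1)$. From $(3,0)$ and $(4,1)$ the third gives all
pairs $(g+3,g)$, and the first gives the rest.
\end{proof}

\section{Reduction of Admissible Triples}

We now record the numerical effect of undoing the two constructions.

\begin{definition}\label{reduction}
A \emph{reduction} of $(s,d,g)$ is a triple $(s',d',g')$ of one of the following
two kinds. In each case we require $z_-\le z\le z_+$.
\begin{itemize}
\item[(P)] For integers $1\le\delta\le s+1$ and
$\max\{1,\binom{\delta-1}{2}\}\le\eps\le\binom{\delta+1}{2}$,
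\begin{gather*}
(s',d',g')=\Bigl(s-1,\ d-\delta,\ g-\binom{\delta-1}{2}-\eps+1\Bigr),\\
z=d'-\eps,\qquad z_-=\binom{s-\delta+1}{2},\qquad z_+=\binom{s-\delta+2}{2}.
\end{gather*}
\item[(Q)] For integers $3\le b\le s-1$ and $1\le\eps\le2b$,
\begin{gather*}
(s',d',g')=(s-2,\ d-b-2,\ g-b-\eps+2),\\
z=2d'-\eps,\qquad z_-=(s-2)(s-b),\qquad z_+=(s-1)(s-b+1).
\end{gather*}
\end{itemize}
\end{definition}

\begin{lemma}\label{lift}
If a reduction of $(s,d,g)$ is realized, then so is $(s,d,g)$.
\end{lemma}

\begin{proof}
Let $C$ be an $s'$-good curve of degree $d'$ and genus $g'$. We may replace $C$ by
a nearby curve.

In case (P), Lemma \ref{deform}(ii) lets us assume that $C$ meets a plane $S$ in
general points. Divide them into sets $\Gamma$ and $Z$ with $|\Gamma|=\eps$, and
put $\cL=\cO_S(\delta)$. In case (Q), take $S$, $\Gamma$ and $Z$ from Proposition
\ref{quadric}, applied to
\[
B=\{(1,b-1),\ (s-3,s-1-b),\ (s-2,s-b)\},
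\]
and put $\cL=\cO_S(2,b)$. The set $B$ is allowed because $3\le b\le s-1$.

In both cases the bounds on $\eps$ give the hypotheses of Proposition \ref{glue}.
The resulting curve $X=C\cup D$ has degree $d$ and arithmetic genus
$g'+g(D)+\eps-1=g$. Moreover $|Z|=z$, while $z_-=h^0(\cL^{-1}(s-1))$ and
$z_+=h^0(\cL^{-1}(s))$. Therefore
\[
H^0(\cI_Z\otimes\cL^{-1}(s-1))=0,\qquad H^1(\cI_Z\otimes\cL^{-1}(s))=0.
\]
We also have $H^2(\cI_Z\otimes\cL^{-1}(s-1))=H^2(\cL^{-1}(s-1))=0$, by the bounds
on $\delta$ and $b$. Since $s'=s-e$, the sequences \eqref{residual} show that $X$
satisfies \eqref{good}. By Lemma \ref{deform}(i), $X$ deforms to an $s$-good
curve.
\end{proof}

The next result says that the reduction process never stops too early.

\begin{proposition}\label{numerical}
Every admissible triple $(s,d,g)$ with $s\ge2$ and $g\ge d-2$ has an admissible
reduction.
\end{proposition}

\begin{proof}
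From $\chi(s-1)\le0$ and $g\ge d-2$ we get
\[
(s-2)d\ge\binom{s+2}{3}-3=(s-2)\,\frac{s^2+5s+12}{6}+1.
\]
Hence $s\ge3$ and
\begin{equation}\label{lower}
d>\frac{s^2+5s+12}{6}.
\end{equation}
For $s=3,4,5,6,7$ this says $d\ge7,9,11,14,17$, respectively.

Put $j=-\chi(s-1)$ and $n=\binom{s+2}{2}-d$. By \eqref{chi} we have
$n=j+\chi(s)\ge j\ge0$. Write $\chi'=\chi_{d',g'}$. A direct calculation gives
\begin{align*}
\chi(t)-\chi'(t-1)&=\tfrac12(t-\delta+1)(t-\delta+2)-z&&\text{in case (P)},\\
\chi(t)-\chi'(t-2)&=(t-1)(t-b+1)-z&&\text{in case (Q)}.
\end{align*}
In both cases, then,
\[
\chi'(s'-1)=-j+(z-z_-),\qquad\chi'(s')=\chi(s)-(z_+-z).
\]
Given $\delta$ or $b$, we always define $\eps$ by requiring
\[
z=\min\{z_-+j,\ z_+\}.
\]
Then $z_-\le z\le z_+$ and $\chi'(s'-1)\le0$. We also have $\chi'(s')\ge0$,
provided that
\begin{equation}\label{star}
z=z_+\qquad\text{or}\qquad n\ge z_+-z_-.
\end{equation}
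Clearly $s'\ge1$, and $d'\ge1$ follows from $\eps\ge1$ and $z\ge0$. So we must
choose $\delta$ or $b$ such that $\eps$ is in the allowed range, \eqref{star}
holds, and $g'\ge0$.

\medskip
\emph{Case 1}: Let $d\ge\frac14(s+1)^2+1$. We use (P). With $m=s-\delta$ we have
$z_+-z_-=m+1$ and
\[
\eps(\delta)=d-\delta-\binom{m+1}{2}-\min\{j,m+1\},\qquad
\eps(\delta)-\eps(\delta-1)\ge m.
\]
Let $\delta$ be the least integer with $\lceil s/2\rceil\le\delta\le s+1$ and
$\eps(\delta)\le\binom{\delta+1}{2}$. It exists because
$\eps(s+1)=d-s-1\le\binom{s+2}{2}$. Note that $\delta\ge2$ and $m\ge-1$.

We first check the lower bound on $\eps=\eps(\delta)$. If
$\delta>\lceil s/2\rceil$, then $\eps(\delta-1)>\binom\delta2$, so
\begin{equation}\label{big}
\eps\ge\binom\delta2+m+1\ge\max\Bigl\{1,\binom{\delta-1}{2}\Bigr\}.
\end{equation}
If $\delta=\lceil s/2\rceil$, then
\[
\delta+\binom{m+2}{2}+\binom{\delta-1}{2}
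=\Bigl\lceil\frac{(s+1)^2}{4}\Bigr\rceil+1\le d,
\]
so $\eps\ge d-\delta-\binom{m+2}{2}\ge\binom{\delta-1}{2}$. This is positive
unless $\delta=2$. In that case $s=3$ or $s=4$, and $\eps\ge7-2-3$ or
$\eps\ge9-2-6$ by \eqref{lower}. So again $\eps\ge1$.

Next we check \eqref{star}. If $z<z_+$, then $m\ge0$ and
\[
d=\delta+\eps+z\le\delta+\binom{\delta+1}{2}+\binom{m+2}{2}-1
=\binom{s+2}{2}-m\delta-1.
\]
Thus $n\ge m\delta+1\ge m+1$.

Finally we check $g'\ge0$. If $\delta\le m+3$, then
$z\ge\binom{m+1}{2}\ge\binom{\delta-2}{2}$, and $g\ge d-2$ gives
\[
g'\ge d-1-\eps-\binom{\delta-1}{2}=z+1-\binom{\delta-2}{2}>0.
\]
If $\delta\ge m+4$, then $\delta>\lceil s/2\rceil$, and \eqref{big} gives
\begin{align*}
d'=z+\eps&\ge\binom{m+2}{2}+\binom\delta2=\frac{s^2+2s+(\delta-m-2)^2}{4}\\
&\ge\frac{s^2+2s+4}{4}\ge\frac{s^2+4s+6}{6}.
\end{align*}
So $\gamma(d',s)\ge0$ by \eqref{gamma}. Since $s'=s-1$, we get
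$g'=\chi'(s')+\gamma(d',s)\ge0$ from \eqref{chi}.

\medskip
\emph{Case 2}: Let $d<\frac14(s+1)^2+1$. The values listed after \eqref{lower}
show that $s\ge8$, and then \eqref{lower} gives $2d\ge5s-2$. We use (Q). Here
$z_+-z_-=2s-b-1$ and
\[
\eps(b)=2d-4-s(s-2)+(s-4)b-\min\{j,2s-b-1\}.
\]
In particular $\eps(b)-\eps(b-1)\le s-3$ and $\eps(s-2)\ge2d-5s+3\ge1$. Let $b$ be
the least non-negative integer with $\eps(b)\ge1$, so that $b\le s-2$. Then
\[
(s-4)b\ge s^2-2s+5-2d>\frac{s^2-6s+5}{2}\ge\frac{(s-4)(s-3)}{2}.
\]
Hence $2b>s-3$, and so $b\ge3$. By the minimality of $b$ we have
$1\le\eps(b)\le s-3<2b$.

Condition \eqref{star} holds because
$n>\binom{s+2}{2}-\frac14(s+1)^2-1=\frac14(s^2+4s-1)\ge2s$. Finally,
$g'\ge d-b-\eps\ge d-2s+5>0$.
\end{proof}

\begin{example}
The proof is an algorithm that can be run by hand. For $s=12$ and $d=38$ we have
$\gamma(38,12)=55$. This case is outside the Brill-Noether range and below the
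range of \cite{BBEM}. Two reductions of type (Q), with $(b,\eps)=(7,8)$ and
$(5,4)$, give
\[
(12,38,55)\to(10,29,42)\to(8,22,35).
\]
Four reductions of type (P), with $(\delta,\eps)=(4,8)$, $(4,8)$, $(3,5)$,
$(3,5)$, then give
\[
(8,22,35)\to(7,18,25)\to(6,14,15)\to(5,11,10)\to(4,8,5).
\]
The last triple is realized by a general curve of degree $8$ and genus $5$.
\end{example}

\section{Maximal Rank, and Applications}

We are ready for the main result.

\begin{theorem}\label{main}
Every admissible triple is realized. Consequently, for integers $d\ge1$ and
$g\ge0$, the following conditions are equivalent. Here $C$ denotes a smooth
connected curve in $\PP^3$ of degree $d$ and genus $g$.
\begin{itemize}
\item[(a)] $g\le\gamma(d)$.
\item[(b)] There is a curve $C$ of maximal rank with $H^1(\cO_C(s(C)-1))=0$.
\item[(c)] There is a curve $C$ with $H^1(\cN_C(-1))=0$.
\item[(d)] There is a curve $C$ with all the properties in \textup{(b)} and
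\textup{(c)}.
\end{itemize}
If they hold, let $s$ be the largest integer with $g\le\gamma(d,s)$. Then the
Hilbert scheme has a nice component whose general member is smooth and connected
and satisfies
\[
h^0(\cI_C(t))=
\begin{cases}
0&\text{if }t<s,\\[2pt]
\binom{t+3}{3}-(dt+1-g)&\text{if }t\ge s.
\end{cases}
\]
\end{theorem}

\begin{proof}
The first statement follows by induction on $s$. If $s=1$ or $g\le d-3$, apply
Corollary \ref{base}. Otherwise apply Proposition \ref{numerical} and Lemma
\ref{lift}.

Assume (a), and let $s\ge1$ be the largest integer with $g\le\gamma(d,s)$. By
\eqref{chi} we have $\chi(s-1)\le0<\chi(s)$, so there is an $s$-good curve $C$ of
degree $d$ and genus $g$. It has the stated Hilbert function, and $s(C)=s$. This
proves (d). The last statement follows from Lemma \ref{deform}(i), since being
$s$-good is an open condition.

Clearly (d) implies (b) and (c). By \eqref{chi}, condition (a) follows once we
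have a curve $C$ and an integer $s\ge1$ with
$H^0(\cI_C(s-1))=H^2(\cI_C(s-1))=0$. Under (b), take $s=s(C)$. Under (c), take $s$
with $\binom{s+1}{2}\le d\le\binom{s+2}{2}$ and use Lemma \ref{deform}(iii).
\end{proof}

\begin{remark}
Condition (c) by itself, and the existence of nice components, have been studied
extensively; see \cite{EH,F,K,P}. We claim no novelty for that part. The content
of the theorem is the maximal rank. Of course there are curves of maximal rank
with $g>\gamma(d)$, for instance most complete intersections, but they have
$H^1(\cO_C(s(C)-1))\ne0$.
\end{remark}

Our first application solves Halphen's problem in Range~A, including the question
of gaps.

\begin{corollary}\label{rangeA}
Let $s\ge2$, $d\ge1$ and $0\le g\le\gamma(d,s)$. Then there is a smooth connected
curve of degree $d$ and genus $g$ that lies on no surface of degree less than $s$.
If $d<(s^2+4s+6)/3$, there is no such curve of any other genus. In particular,
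throughout Range~A,
\[
G(d,s)=d(s-1)+1-\binom{s+2}{3}.
\]
\end{corollary}

\begin{proof}
Existence is immediate from Theorem \ref{main}. For the converse we recall
Hartshorne's argument \cite{H}. If $H^0(\cI_C(s-1))=0$, then
$h^0(\cO_C(s-1))\ge\binom{s+2}{3}$. If $\cO_C(s-1)$ were special, Clifford's
theorem would give $\binom{s+2}{3}\le\frac12d(s-1)+1$, that is,
$d\ge(s^2+4s+6)/3$. So it is nonspecial, and Riemann-Roch gives
$g\le\gamma(d,s)$. Finally, $\gamma(d,s)\ge0$ in Range~A by \eqref{gamma}.
\end{proof}

For the second application we return to the properties that Migliore and Nagel
found for minimal tetrahedral curves.

\begin{corollary}\label{linear}
Let $s\ge2$. There is a smooth connected curve $C\subset\PP^3$ of degree $d$ whose
ideal has a linear resolution, with generators of degree $s$, if and only if
\[
\frac{s^2+4s+6}{6}\le d\le\binom{s+1}{2}.
\]
Such a curve has genus $\gamma(d,s)$, and its resolution is
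\[
0\to R(-s-2)^{\binom{s+1}{2}-d}\to R(-s-1)^{s(s+2)-2d}\to
R(-s)^{\binom{s+2}{2}-d}\to I_C\to0.
\]
One can choose $C$ to be a smooth point of a nice component and, if
$d\le\binom s2$, to be minimal in its even liaison class.
\end{corollary}

\begin{proof}
A linear resolution with Betti numbers $\beta_1,\beta_2,\beta_3$ gives
$\chi(s-1)=0$, $\chi(s)=\beta_1$, $\chi(s-2)=-\beta_3$ and
$\beta_2=\beta_1+\beta_3-1$. By \eqref{chi}, the genus and the Betti numbers are
as stated. The bounds on $d$ say that $g\ge0$ and $\beta_3\ge0$.

Conversely, assume these bounds and put $g=\gamma(d,s)$. Then
$\chi(s-2)\le0=\chi(s-1)$, so there is an $(s-1)$-good curve $C$ of degree $d$ and
genus $g$. Its ideal is $s$-regular and contains no form of degree $s-1$. Hence
the resolution is linear. By Lemma \ref{deform}(i), $C$ is a smooth point of a
nice component.

If $d\le\binom s2$, then by Lemma \ref{deform}(iii) we may assume that
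$H^1(\cO_C(s-3))=0$. So the index of speciality
$e(C)=\max\{t\mid H^1(\cO_C(t))\ne0\}$ satisfies $s(C)\ge e(C)+4$. By the theorem
of Lazarsfeld and Rao \cite{LR}, a curve with this property is minimal in its even
liaison class.
\end{proof}

In particular, every non-trivial minimal tetrahedral curve with $s\ge 2$ and
non-negative arithmetic genus shares its Betti table with a smooth connected curve
on a nice component.

\section{Remarks and problems}

\begin{remark}
The general curve in Theorem \ref{main} has a plane section $A$ of maximal rank,
by Lemma \ref{deform}(ii). The exact sequence
\[
H^0(\cI_A(t))\to H^1(\cI_C(t-1))\to H^1(\cI_C(t))\to H^1(\cI_A(t))
\]
then shows that its Hartshorne-Rao module has the weak Lefschetz property.
\end{remark}

Several problems are left open by this work.

\begin{question}
\begin{enumerate}
\item For which $0\le g\le\gamma(d)$ is there a smooth curve with natural
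cohomology, so that for each $t\ge 0$ at most one of the groups $H^i(\cI_C(t))$ is
non-zero? Our argument does not control $H^1(\cO_C(t))$ for small $t$.

\item Can the curves in Theorem \ref{main} be chosen with the smallest Betti
numbers that their Hilbert function allows? Corollary \ref{linear} gives a
positive answer when $g=\gamma(d,s)$ and $d\le\binom{s+1}{2}$.

\item Does a minimal tetrahedral curve of non-negative genus lie on one of the
components constructed here? Do different sequences of reductions lead to
different components?

\item Can the method be extended to locally Cohen-Macaulay curves of negative
genus? This is related to the maximum genus problem studied in \cite{BLS}.
\end{enumerate}
\end{question}

\end{document}
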